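\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\im}{\operatorname{im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Trace functions over lattice points on spheres]{Bounds for sums of trace functions over lattice points on spheres in the P\'olya--Vinogradov range}
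\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be a prime, and let $K$ be the trace function of an irreducible ramified sheaf on the quadric $x_1^2+\dots+x_d^2=N$ over $\F_q$, where $d\geq4$. We save a power of $q$ in the sum of $K$ over the integer solutions as soon as their number is slightly larger than the square root of the number of solutions modulo $q$. For four squares the range is $N\geq q^{3/2+\eta}$. The proof amplifies the sum with quaternionic Hecke operators.
\end{abstract}
\maketitle

\section{Introduction}

Let $q$ be a prime and let $K$ be a trace function modulo $q$, such as a Dirichlet character or a normalized Kloosterman sum. A basic problem is to find cancellation when $K$ is summed over a set that is much smaller than a complete residue system. For an interval $I$ of length at most $q$, the completion method of P\'olya and Vinogradov and Deligne's theorem give
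\begin{equation}\label{PV}
\sum_{x\in I}K(x)\ll q^{1/2}\log q,
\end{equation}
unless $K$ correlates with an additive character; see \cite[\S6]{FKMS1}. Thus a power is saved once the number of terms exceeds the square root of the number of residue classes by a small power of $q$. This is called the P\'olya--Vinogradov range. See \cite{FKM,FKMRRS} for refinements at its edge. Shorter sums can be treated when $K$ has multiplicative structure, as in the work of Burgess \cite{Bur} on intervals and of Pierce and Xu \cite{PX} on boxes.

In this paper the set of summation is
\[
S_N=\{x\in\Z^d : |x|^2=N\},\qquad |x|^2=x_1^2+\dots+x_d^2,\qquad d\geq4.
\]
It is classical that $|S_N|\ll_\varepsilon N^{d/2-1+\varepsilon}$, and that $|S_N|\gg N^{d/2-1}$ if $d\geq5$ or $N$ is odd. We assume that $q\nmid 2N$. The reduction of $S_N$ modulo $q$ lies on the smooth affine quadric $V$ given by $|x|^2=N$, which has about $q^{d-1}$ points. The P\'olya--Vinogradov range for this problem is therefore $N^{d/2-1}>q^{(d-1)/2}$, or equivalently $N^{d-2}>q^{d-1}$.

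The distribution of $S_N$ modulo $q$ is understood when $N$ is much larger than this. Sardari \cite{Sar} showed that every point of $V(\F_q)$ lifts to $S_N$ if $d\geq5$ and $N\gg q^{4+\varepsilon}$, or if $d=4$ and $N\gg q^{6+\varepsilon}$ is odd. For $d=4$ the Ramanujan bound, used as by Lubotzky, Phillips and Sarnak \cite{LPS}, gives equidistribution in mean square for odd $N\geq q^{3+\varepsilon}$. No equidistribution statement of this kind can hold when $|S_N|=o(q^{d-1})$, since $S_N$ then misses almost all of $V(\F_q)$.

We call $K$ \emph{admissible} if it is the trace function of a geometrically irreducible lisse sheaf of weight zero on an open subset $U\subset V$, and this sheaf is ramified along some divisor of $V$. We extend $K$ by zero outside $U$. Section \ref{sec:trace} gives the precise definition, together with that of the complexity of $K$. Our main result covers the whole P\'olya--Vinogradov range.

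\begin{theorem}\label{main}
For every $d\geq4$ there is a constant $c>0$ with the following property. Let $q\nmid 2N$ be a prime and let $K$ be an admissible trace function on $V$. If $0<\eta\leq1/2$ and $N^{d/2-1}\geq q^{(d-1)/2+\eta}$, then
\[
\sum_{x\in S_N}K(x)\ll N^{d/2-1+\varepsilon}q^{-c\eta^2}
\]
for every $\varepsilon>0$. The number of $x\in S_N$ whose reduction lies outside $U$ satisfies the same bound. The implied constants depend only on $d$, $\eta$, $\varepsilon$ and the complexity of $K$.
\end{theorem}

The ramification hypothesis cannot simply be dropped. The function $\exp(2\pi ix_1/q)$ is $1+o(1)$ on $S_N$ when $N=o(q^2)$, and such $N$ are allowed in the theorem. On the other hand, the hypothesis holds for the usual multiplicative characters, Kloosterman fractions and Kloosterman sums. We give two consequences for sums of four squares.

\begin{corollary}\label{cor}
Fix $\eta>0$ and $C>2$, and let $d=4$. Let $q\to\infty$ through primes, and let $N$ be odd and prime to $q$, with $q^{3/2+\eta}\leq N\leq q^C$.
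\begin{enumerate}
\item The number of representations $N=x_1^2+x_2^2+x_3^2+x_4^2$ in which all four integers $x_i$ are primitive roots modulo $q$ is
\[
(1+o(1))\Big(\frac{\varphi(q-1)}{q-1}\Big)^4|S_N|.
\]
\item Let $f\in\F_q[x_1,\dots,x_4]$ have bounded degree and be nonconstant on $V$. As $x$ runs over $S_N$, the normalized Kloosterman sums $q^{-1/2}S(1,f(x);q)$ become equidistributed for the Sato--Tate measure.
\end{enumerate}
\end{corollary}

At the lower end of this range the variables have size about $q^{3/4}$, and $S_N$ occupies about $q^{3/2}$ of the $q^3$ points of $V(\F_q)$. The upper bound on $N$ serves only to absorb the factor $N^\varepsilon$.

\medskip

We compare the range with what direct methods can be expected to give; this paragraph is heuristic and is not used later. If one grants square root cancellation in every complete sum that arises, Kloosterman's form of the circle method leads to a bound of size $(Nq)^{(d-1)/4}$. This is nontrivial for $N^{d-3}>q^{d-1}$, so Theorem \ref{main} gains one variable over it. For $d=4$ the sum is a Fourier coefficient of a theta series of level about $q^2$. Deligne's bound, with an optimal estimate for the Petersson norm, would then lead to the range $N>q^2$. When $d\geq5$ and $K$ is a product of functions of one variable, the circle method does better, because it reduces the problem to sums over intervals. We know of no earlier result that reaches the P\'olya--Vinogradov range for a general $K$ in any dimension.

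The constant $c$ that we obtain is very small. Our method does not go below the P\'olya--Vinogradov range. It also does not cover $d=3$, where a lattice point has only boundedly many Hecke neighbors at each prime.

\medskip

The proof is an amplification argument. Iwaniec and Sarnak \cite{IS} used Hecke operators to bound an eigenfunction. Here we use the fact that they preserve the uniform measure on $S_N$, as in Linnik's ergodic method; see \cite{EMV}. The Hecke operators take the place of the additive shifts in the high moment arguments of Davenport and Erd\H{o}s \cite{DE} and Burgess \cite{Bur}. The resulting complete sums are treated by Xu's method of deducing a stratification from moments \cite{Xu}. Fouvry, Kowalski, Michel and Sawin \cite{FKMS2} extended this method to general trace functions by means of quantitative sheaf theory \cite{QST}, and we follow their approach.

\subsection{Outline of the proof}
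A Hecke operator at $p$ moves $x\in S_N$ by a rational rotation $g$ with denominator $p$ such that $gx$ is again integral. The set of such rotations depends only on $x$ modulo $p$. We apply a bounded number of these operators, at primes that are small powers of $q$, and split $S_N$ into residue classes. On each class, $K$ is replaced by an average
\[
F(v)=\sum_g\mu(g)K(gv),
\]
where $\mu$ is a probability measure on $\SO_d(\F_q)$. We then apply H\"older's inequality and extend the sum to all of $V(\F_q)$. This gives the amplification inequality of Proposition \ref{amp}, and reduces the theorem to the bound
\begin{equation}\label{goal}
\sum_{v\in V(\F_q)}|F(v)|^{2r}\ll q^{(d-1)/2}
\end{equation}
for some $r\ll1/\eta$.

Opening the power in \eqref{goal} produces complete sums $\Sigma(\bg)$ indexed by $2r$-tuples of rotations. In Section \ref{sec:complete} we show that these have square root cancellation outside a subvariety whose codimension grows linearly with $r$ (Proposition \ref{strat}). This is where the ramification is used.

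The degree of this subvariety grows with $r$ as well. We must therefore show that $\mu$ gives mass $O(q^{-\delta})$ to every proper subvariety of $\SO_d$ modulo $q$, with an exponent $\delta$ that is \emph{independent of the degree}. This is Proposition \ref{count}, proved in Section \ref{sec:returns}. We first count how often a Hecke operator carries a given line or isotropic plane to another one. This controls cosets of subgroups. By letting the primes increase quickly we arrange that $\mu$ is a convolution, and this allows us to pass from subgroups to arbitrary subvarieties. The two propositions are combined in Section \ref{sec:proof}.

\section{Notation}

We write $A\ll B$ or $A=O(B)$ if $|A|\leq CB$ for some constant $C$. Implied constants may always depend on $d$, on $\varepsilon$ when it appears, and on the complexity of $K$. They are independent of $q$ and $N$ unless we say otherwise. We put $k=\F_q$, and we let $k_\nu$ be the extension of degree $\nu$ in an algebraic closure $\bar k$.

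\subsection{Varieties and measures}
Let $G=\SO_d$ over $k$, and put
\[
n=\dim V=d-1,\qquad e=\dim G.
\]
For $v\in V(\bar k)$, the map $g\mapsto gv$ is a smooth surjection $G_{\bar k}\to V_{\bar k}$. Its fibers are cosets of $\SO(v^\perp)$, so they are irreducible.

The \emph{degree} of a closed subset of affine space over $\bar k$ is the sum of the degrees of its irreducible components. We use the standard fact that the following operations preserve boundedness of degree, uniformly in the characteristic: taking intersections, components and singular loci; taking preimages under polynomial maps of bounded degree; taking the closure of the locus where the fibers of a projection exceed a given dimension; and taking the stabilizer of a closed subset of a group. See \cite[\S3 and Appendix A]{BGT}.

Let $Y$ be $\SO_4$ or $\SO_d$, and let $0<\theta\leq1$. We say that a probability measure $\mu$ on $Y(k)$ is \emph{$\theta$-spread} if
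\[
\mu(W)\ll_\Delta\theta
\]
for every $\Delta$ and every closed $W\subsetneq Y_{\bar k}$ of degree at most $\Delta$. Here the implied constant depends only on $\Delta$ and $d$.

\subsection{Trace functions}\label{sec:trace}
Fix a prime $\ell\neq q$ and identify $\overline{\Q}_\ell$ with $\mathbb{C}$. Let $h\in k[x_1,\dots,x_d]$ be a polynomial that does not vanish identically on $V$. Put $Z=V\cap\{h=0\}$ and $U=V\setminus Z$. Let $\cF$ be a lisse $\overline{\Q}_\ell$-sheaf on $U$ that is pure of weight zero, and let $K$ be its trace function, extended by zero to $V(k)$. We use the same letter for the trace function on $V(k_\nu)$. Note that $|K|\leq\operatorname{rank}\cF$, and that $\overline K$ is the trace function of the dual $\cF^\vee$.

We say that $K$ is \emph{admissible} if $\cF$ is geometrically irreducible, and there is an irreducible component $D$ of $Z_{\bar k}$ whose inertia group acts nontrivially on $\cF$. The \emph{complexity} of $K$ is the maximum of $\deg h$, the rank of $\cF$, and the complexity, in the sense of \cite{QST}, of the extension of $\cF$ by zero to $\mathbb{A}^d$. We need the following properties of the latter notion, for varieties and maps of bounded degree in affine spaces of bounded dimension.
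\begin{itemize}
\item[(Q1)] Tensor products, duals, pullbacks and direct images with compact support of complexes of bounded complexity have bounded complexity. In particular, their stalks have bounded total dimension \cite[Theorem 6.8 and Proposition 6.21]{QST}.
\item[(Q2)] For a complex of bounded complexity on a variety $X$, the complement of the largest open set on which $X$ is smooth and the cohomology sheaves are lisse has bounded degree \cite[Theorem 6.23]{QST}.
\end{itemize}

The following examples have complexity bounded in terms of the degrees involved and of $j$, by (Q1) and \cite[\S7]{QST}.

(a) Let $\chi$ be a multiplicative character, and let $f_1\neq0$ and $f_2$ be rational functions on $V$ of bounded degree. For large $q$, the function $\chi(f_1(x))\exp(2\pi if_2(x)/q)$ is admissible if $f_2$ has a pole on $V$, or if $f_1$ has a zero or pole on $V$ whose multiplicity is not divisible by the order of $\chi$. Likewise, $\chi_1(x_1)\cdots\chi_d(x_d)$ is admissible unless all the $\chi_i$ are trivial.

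(b) Let $f$ be a polynomial that is nonconstant on $V$. It has a zero on $V_{\bar k}$, because the semisimple group $G$ has no nonconstant units. The Kloosterman sheaf $\mathcal{K}l_2$ has geometric monodromy group $\SL_2$ and nontrivial unipotent monodromy at $0$ \cite{Katz}. The pullback $f^*\mathcal{K}l_2$ therefore also has monodromy group $\SL_2$, and has nontrivial unipotent monodromy along $f=0$. Hence the trace function of $\operatorname{Sym}^jf^*\mathcal{K}l_2$ is admissible for every $j\geq1$.

\subsection{Quaternions and Hecke operators}\label{sec:hecke}
We identify $\Z^4$ with the order $\cO$ of Hamilton quaternions with integer coordinates, so that $|x|^2=x\bar x$. Let $p$ be an odd prime and fix an isomorphism $\cO/p\cO\simeq M_2(\F_p)$. If $|\alpha|^2=p$, then $\alpha$ has rank one modulo $p$. We write $\ker\alpha$ and $\im\alpha$ for its kernel and image in $\F_p^2$, and note that $\im\bar\alpha=\ker\alpha$.

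If $\alpha_1$ and $\alpha_2$ have norm $p$ and the same kernel, then $\alpha_1\bar\alpha_2/p$ is one of the eight units of $\cO$. By Jacobi's formula there are $8(p+1)$ elements of norm $p$. It follows that every line in $\F_p^2$ is the kernel of exactly eight of them.

For an invertible $b\in\cO/p\cO$, define
\[
\cH_p(b)=\{(\alpha,\beta)\in\cO^2:\ |\alpha|^2=|\beta|^2=p,\ \ \alpha b\bar\beta\equiv0\bmod p\}.
\]
The congruence says that $b\ker\beta=\ker\alpha$; compare \cite{CK}. Hence each $\alpha$ and each $\beta$ occurs in eight pairs, and $|\cH_p(b)|=64(p+1)$. To a pair we attach the rotation
\[
g_{\alpha,\beta}(x)=\alpha x\bar\beta/p=\alpha x\beta^{-1},\qquad g_{\alpha,\beta}\in\SO_4(\Z[1/p]).
\]
We let $\pi_{p,b}$ be the law of $g_{\alpha,\beta}$ when $(\alpha,\beta)$ is uniform in $\cH_p(b)$.

Let $I\subset\{1,\dots,d\}$ have four elements. We write $x_I\in\cO$ for the corresponding coordinates of $x\in\Z^d$, and we let $\SO_4$ act on these coordinates. The \emph{Hecke step} of type $(p,I)$ sends $x\in S_N$ to $gx\in S_N$. Here $g$ is chosen with law $\pi_{p,x_I}$ if $p\nmid|x_I|^2$, and $g=1$ otherwise. The step preserves $|x_I|^2$. If $(\alpha,\beta)\in\cH_p(x_I)$ sends $x$ to $y$, then $(\bar\alpha,\bar\beta)\in\cH_p(y_I)$ sends $y$ to $x$. The transition matrix is therefore symmetric, and \emph{a Hecke step preserves the uniform measure on $S_N$}.

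\section{Amplification}

In this section we construct the amplifier and prove the basic inequality. We then state the two estimates that are proved in Sections \ref{sec:returns} and \ref{sec:complete}, and deduce the results of the introduction from them.

\subsection{The amplifier and an amplification inequality}
Let $s=6\binom d4$. Let $I_1,\dots,I_s$ be a list of the four-element subsets of $\{1,\dots,d\}$ in which each subset appears six times in a row. Put $A=1000d$ and let $P$ be a large parameter. Suppose that $p_1,\dots,p_s$ are primes with
\begin{equation}\label{primes}
P^{A^{i-1}}\leq p_i\leq 2P^{A^{i-1}},\qquad p_i\nmid N,\qquad p_s^5\leq q\leq N.
\end{equation}
Put $M_i=p_1\cdots p_i$ and $M_0=1$. Then $M_i\ll P^{2A^{i-1}}$ for $i\geq1$, and so
\begin{equation}\label{moduli}
M_{i-1}^d\ll p_i^{1/500},\qquad M_s^d\ll P^{2dA^{s-1}}.
\end{equation}

Let $X_s$ be uniformly distributed on $S_N$. For $i=s,\dots,1$, let $X_{i-1}=g_iX_i$ be obtained from $X_i$ by a Hecke step of type $(p_i,I_i)$. Each $X_i$ is uniform on $S_N$, and $X_0=g_1\cdots g_sX_s$. We record the residue classes
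\[
b_i=X_i\bmod M_i,\qquad \bb=(b_0,\dots,b_s).
\]

The law used to choose $g_i$ depends only on $b_i$; call it $\pi_i(\,\cdot\mid b_i)$. The denominator of $g_i$ is prime to $M_{i-1}$, so $b_{i-1}\equiv g_ib_i\bmod M_{i-1}$. The probability that $\bb$ takes a given value, and that $(X_s,g_1,\dots,g_s)=(x,\gamma_1,\dots,\gamma_s)$, is therefore
\begin{equation}\label{factor}
\frac{1_{x\equiv b_s\ (M_s)}}{|S_N|}\prod_{i=1}^s\pi_i(\gamma_i\mid b_i)\,1_{\gamma_ib_i\equiv b_{i-1}\ (M_{i-1})}.
\end{equation}
It follows that $X_s,g_1,\dots,g_s$ are \emph{independent conditionally on $\bb$}. We consider only values of $\bb$ that have positive probability. Let $w_i(\bb)$ be the sum over $\gamma_i$ of the $i$th factor in \eqref{factor}. This is the probability of $b_{i-1}$ given $b_i$. The conditional law $\mu_{\bb,i}$ of $g_i$ satisfies
\begin{equation}\label{cond}
\mu_{\bb,i}\leq w_i(\bb)^{-1}\pi_i(\,\cdot\mid b_i).
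\end{equation}
Our amplifier is the measure $\mu_\bb$ on $G(k)$ obtained by reducing $\mu_{\bb,1}*\dots*\mu_{\bb,s}$ modulo $q$.

For $r\geq1$ and $\bg=(\gamma_1,\dots,\gamma_{2r})\in G(k)^{2r}$, define
\begin{equation}\label{Sigma}
\Sigma(\bg)=\sum_{v\in V(k)}\prod_{i=1}^rK(\gamma_iv)\overline{K(\gamma_{r+i}v)}.
\end{equation}
Let $\rho$ be the largest number of points of $S_N$ in one residue class modulo $q$. Fixing $d-2$ coordinates and using the divisor bound for the other two, we find that
\begin{equation}\label{rho}
\rho\ll N^\varepsilon(1+N^{1/2}/q)^{d-2}.
\end{equation}

\begin{proposition}\label{amp}
Let $\Omega$ be any set of values of $\bb$, and let $r\geq1$. Then
\[
\sum_{x\in S_N}K(x)\ll|S_N|\,\PP(\bb\notin\Omega)+|S_N|^{1-\frac1{2r}}\Big(M_s^d\,\rho\,\max_{\bb\in\Omega}\sum_{\bg}\mu_\bb^{\otimes2r}(\bg)|\Sigma(\bg)|\Big)^{\frac1{2r}}.
\]
\end{proposition}

\begin{proof}
Put $F_\bb(v)=\sum_g\mu_\bb(g)K(gv)$. By conditional independence,
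\[
\frac1{|S_N|}\sum_{x\in S_N}K(x)=\EE K(X_0)=\EE F_\bb(X_s).
\]
The event $\bb\notin\Omega$ contributes $O(\PP(\bb\notin\Omega))$. Let $w(\bb)=\prod_iw_i(\bb)$. By H\"older's inequality and \eqref{factor},
\[
\big|\EE[1_{\bb\in\Omega}F_\bb(X_s)]\big|^{2r}\leq\frac1{|S_N|}\sum_{\bb\in\Omega}w(\bb)\sum_{\substack{x\in S_N\\x\equiv b_s}}|F_\bb(x)|^{2r}\leq\frac{\rho}{|S_N|}\sum_{\bb\in\Omega}w(\bb)\sum_{v\in V(k)}|F_\bb(v)|^{2r}.
\]
For fixed $b_s$ the weights $w(\bb)$ add up to at most $1$, so $\sum_\bb w(\bb)\leq M_s^d$. Expanding the power shows that the last sum over $v$ equals $\sum_\bg\mu_\bb^{\otimes2r}(\bg)\Sigma(\bg)$.
\end{proof}

\subsection{Bounds for sums over the sphere}\label{sec:proof}
The first estimate says that the amplifier usually avoids subvarieties.

\begin{proposition}\label{count}
Assume \eqref{primes}, with $P$ sufficiently large. There is a set $\Omega$ such that
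\[
|S_N|\,\PP(\bb\notin\Omega)\ll N^{d/2-1+\varepsilon}P^{-1/500},
\]
and such that $\mu_\bb$ is $P^{-1/6400}$-spread on $G$ for every $\bb\in\Omega$.
\end{proposition}

The second estimate says that the complete sums are usually as small as possible.

\begin{proposition}\label{strat}
Let $K$ be admissible, let $m\geq1$, and put $r=mn$. There is a closed set $B\subset G^{2r}$ of codimension at least $m$ and degree $O_m(1)$ such that $\Sigma(\bg)\ll_mq^{n/2}$ for all $\bg\in G(k)^{2r}$ outside $B$.
\end{proposition}

The two are linked by the following form of the Schwartz--Zippel lemma.

\begin{lemma}\label{SZ}
Let each of $Y_1,\dots,Y_l$ be $\SO_4$ or $\SO_d$, and let $\mu_i$ be $\theta$-spread on $Y_i$. If $B\subset\prod Y_i$ is closed, of codimension at least $m\geq1$ and of degree at most $\Delta$, then $(\mu_1\otimes\dots\otimes\mu_l)(B)\ll_{l,\Delta}\theta^{\lceil m/e\rceil}$.
\end{lemma}

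\begin{proof}
We use induction on $l$. For $l=0$ the set $B$ is empty. For $l\geq1$, consider the fibers $B_y\subset Y_2\times\dots\times Y_l$ over $y\in Y_1$. They have bounded degree and codimension at least $m-e$. Outside a proper closed set of $y$ of bounded degree, they have codimension at least $m$. These $y$ contribute $O(\theta^{\lceil m/e\rceil})$. The other $y$ have measure $O(\theta)$, and their fibers have measure $O(\theta^{\lceil m/e\rceil-1})$. The last bound is trivial if $m\leq e$, and follows from the induction hypothesis otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $q$ is large and that $N\leq q^{2/\varepsilon}$, since otherwise the trivial bound suffices. Put
\[
P=q^\tau,\qquad \tau=\frac{\eta}{4dA^{s-1}}.
\]
The integer $N$ has boundedly many prime factors larger than $P$, so primes satisfying \eqref{primes} exist. By \eqref{moduli}, $M_s^d\ll q^{\eta/2}$. Let $\Omega$ be as in Proposition \ref{count}, and put
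\[
\theta=P^{-1/6400},\qquad m=\lceil3200\,ne/\tau\rceil,\qquad r=mn.
\]
Then $\theta^{m/e}\leq q^{-n/2}$, and $r\leq C_d/\eta$ for a constant $C_d$ depending only on $d$.

Let $\bb\in\Omega$. We use Proposition \ref{strat} outside $B$. On $B$ we use Lemma \ref{SZ} and the trivial bound $\Sigma(\bg)\ll q^n$. This gives
\[
\sum_\bg\mu_\bb^{\otimes2r}(\bg)|\Sigma(\bg)|\ll q^{n/2}+q^n\theta^{m/e}\ll q^{n/2}.
\]
By \eqref{rho}, the hypothesis on $N$, and the inequalities $(d-3)/2\geq1/2\geq\eta$,
\[
\rho\,q^{n/2}\ll N^\varepsilon\big(q^{n/2}+N^{d/2-1}q^{-(d-3)/2}\big)\ll N^{d/2-1+\varepsilon}q^{-\eta}.
\]
Proposition \ref{amp} now yields
\[
\sum_{x\in S_N}K(x)\ll N^{d/2-1+\varepsilon}\big(q^{-\tau/500}+q^{-\eta/(4r)}\big),
\]
which proves the first assertion.

For each $v\in V(k)$, the set $\{g:gv\in Z\}$ is a proper closed subset of $G$ of bounded degree. Conditional independence therefore gives $\PP(X_0\bmod q\in Z)\ll\PP(\bb\notin\Omega)+\theta$. This proves the second assertion.
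\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $\eta\leq1/2$. Since $N$ is odd, $|S_N|\geq8N$. Since $N\leq q^C$, a small enough choice of $\varepsilon$ makes the bounds in Theorem \ref{main} equal to $O(|S_N|q^{-\delta})$ with $\delta=c\eta^2/2$.

The indicator function of the primitive roots is a linear combination of multiplicative characters. The principal character has coefficient $\varphi(q-1)/(q-1)$, and the absolute values of the coefficients add up to $q^{o(1)}$. We multiply four copies of this expansion. The principal term counts the points of $S_N$ with $x_1x_2x_3x_4\not\equiv0$ modulo $q$, of which there are $|S_N|(1+O(q^{-\delta}))$. All other terms are $O(|S_N|q^{-\delta})$ by example (a). This proves (1).

The points with $f(x)\equiv0$ modulo $q$ are negligible by the second assertion of the theorem. Part (2) then follows from example (b) and Weyl's criterion for $\operatorname{SU}(2)$.
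\end{proof}

\section{Estimates of Hecke returns modulo \texorpdfstring{$q$}{q}}\label{sec:returns}

This section contains the proof of Proposition \ref{count}. We identify $\cO\otimes\bar k$ with $M_2(\bar k)$. Then $\SO_4$ is the image of $\SL_2\times\SL_2$, where $(a,a')$ acts by $x\mapsto axa'^{-1}$. We call a subspace of $M_2(\bar k)$ \emph{special} if it is a line spanned by an invertible matrix, or a plane of the form $\{x:\im x\subset l\}$ or $\{x:xl=0\}$ for a line $l\subset\bar k^2$. The group $\SO_4$ preserves each of these three families.

\subsection{Returns to a special subspace}

\begin{lemma}\label{lattice}
Let $\Lambda\subset\Z^4$ be a subgroup of index $L\leq\infty$, and let $T\geq1$. Then
\[
\#\{x\in\Lambda:|x|^2=T\}\ll T^\varepsilon\big(T^{1/2}+TL^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Replace $\Lambda$ by the subgroup generated by the points being counted. This does not decrease $L$. Let $u_1,\dots,u_t$ be a reduced basis, so that $1\leq|u_1|\leq\dots\leq|u_t|\ll T^{1/2}$. A point $\sum c_iu_i$ of norm $T$ has $c_i\ll T^{1/2}/|u_i|$. The case $t\leq1$ is trivial. Otherwise, fix the $c_i$ with $i\geq3$. Then $(c_1,c_2)$ satisfies a quadratic equation with positive definite quadratic part and integer coefficients of size $T^{O(1)}$. By completing the square and using the divisor bound, it has $O(T^\varepsilon)$ solutions. If $t\leq3$, there are $O(T^{1/2})$ choices for the fixed coordinates. If $t=4$, there are $O(T/|u_3||u_4|)$ choices, and $|u_3||u_4|\geq L^{1/2}$ by Hadamard's inequality.
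\end{proof}

In the next lemma a common solution modulo $q$ is replaced by a rational one. Steps of this kind are standard in the counting of Hecke returns. See \cite[\S4]{Hou} for a version at a real place, due to Marshall, which also concerns a four-dimensional orthogonal representation.

\begin{lemma}\label{returns}
Let $p$ be a sufficiently large prime with $p^5\leq q$. There is a union $\mathcal E_p$ of $O(p^{0.51})$ lines through the origin in $\cO/p\cO$ with the following property. If $b\notin\mathcal E_p$ is invertible and $E,E'$ are special subspaces, then
\[
\pi_{p,b}\{g:gE=E'\}\leq p^{-1/100}.
\]
\end{lemma}

\begin{proof}
Suppose first that $E$ is a plane. The condition $g_{\alpha,\beta}E=E'$, if it can hold at all, has the form $\alpha l=l'$ or $\beta l=l'$. By symmetry we consider the first form. It confines $\alpha$ to a linear hyperplane over $\bar k$. The determinant of any four such $\alpha$ is then divisible by $q$. It is at most $p^2<q$ in absolute value, so it vanishes. Hence these $\alpha$ lie in a subgroup of rank at most three, and Lemma \ref{lattice} shows that there are $O(p^{1/2+\varepsilon})$ pairs. This is acceptable for every $b$.

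Now let $E$ and $E'$ be spanned by matrices $y_0$ and $y_1$ of determinant one. The condition is $g_{\alpha,\beta}y_0=\pm y_1$. If the asserted bound fails, then after changing the sign of $y_1$ if necessary, the set
\[
\mathcal R=\{(\alpha,\beta)\in\cH_p(b):\alpha y_0=y_1\beta\}
\]
has at least $p^{0.99}$ elements. We show that this confines $b$ to $O(p^{0.51})$ lines that depend only on $p$.

Consider the equations $\alpha z_0=z_1\beta$, for $(\alpha,\beta)\in\mathcal R$, in the eight coordinates of $(z_0,z_1)$. This is a linear system with integer coefficients, and it has a nonzero solution over $\bar k$. Its $8\times8$ minors are thus divisible by $q$. Each row has length $\sqrt{2p}$, so the minors are at most $(2p)^4<q$ in absolute value, and they vanish. Hence there is a nonzero solution in rational quaternions. Taking norms gives $|z_0|=|z_1|\neq0$. We scale the solution so that $z_0$ is a primitive element of $\cO$.

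The map $\phi(\xi)=z_1^{-1}\xi z_0$ is a rational isometry, and $\phi(\alpha)=\beta$ for $(\alpha,\beta)\in\mathcal R$. In particular, distinct pairs in $\mathcal R$ have distinct $\alpha$ and distinct $\beta$. All these $\alpha$ lie in $\Lambda=\cO\cap\phi^{-1}(\cO)$. By Lemma \ref{lattice}, the index $L$ of $\Lambda$ is at most $p^{0.03}$. The matrix of $L\phi$ has integer entries of absolute value at most $L$. There are therefore $O(p^{17\cdot0.03})=O(p^{0.51})$ possibilities for $\phi$. Moreover $\phi$ determines $z_0$ up to sign, because $\phi(1)^{-1}\phi(\xi)=z_0^{-1}\xi z_0$.

It remains to show that $b$ is a multiple of $z_0$ modulo $p$. For all $(\alpha,\beta)\in\mathcal R$ we have $\alpha z_0\bar\beta=pz_1$. If this element of $\cO$ were nonzero modulo $p$, it would determine the line $\im\alpha=\ker\bar\alpha$, leaving at most eight choices of $\alpha$. So it is zero modulo $p$, and
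\[
z_0\ker\beta\subset\ker\alpha=b\ker\beta\qquad\text{for all }(\alpha,\beta)\in\mathcal R.
\]
Thus $b^{-1}z_0$ maps each of at least three distinct lines of $\F_p^2$ into itself, and is a scalar. The scalar is nonzero because $z_0$ is primitive.
\end{proof}

\subsection{From subgroups to subvarieties}

\begin{lemma}\label{subgroup}
Let $J\subsetneq\SO_4$ be a closed subgroup over $\bar k$ of degree at most $\Delta$. If $q$ is sufficiently large in terms of $\Delta$, then the identity component $J^\circ$ preserves a special subspace.
\end{lemma}

\begin{proof}
Let $\tilde J$ be the identity component of the preimage of $J$ in $\SL_2\times\SL_2$, with its reduced structure. If one of its two projections is not surjective, then its image is connected of dimension at most two. It is then solvable and fixes a line $l$, so $J^\circ$ preserves one of the two planes attached to $l$.

Suppose that both projections are surjective. Their kernels are proper normal subgroups of $\SL_2$, so they are finite. The projections have degree $O_\Delta(1)$, and are therefore separable for large $q$. It follows that the Lie algebra of $\tilde J$ is the graph of an automorphism of $\mathfrak{sl}_2$. It thus equals $\{(yXy^{-1},X):X\in\mathfrak{sl}_2\}$ for an invertible matrix $y$. Every $(a,a')\in\tilde J$ normalizes this Lie algebra, which forces $aya'^{-1}\in\bar ky$.
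\end{proof}

The proof of the next lemma is an induction on dimension of the type used by Larsen and Pink \cite{LP}. See \cite{BB} for non-concentration estimates for random walks in which the exponent is likewise independent of the degree.

\begin{lemma}\label{conv}
Let $0<\theta\leq1$, and let $\mu_1,\dots,\mu_6$ be probability measures on $\SO_4(k)$. Suppose that $\mu_j\{g:gE=E'\}\leq\theta$ for all $j$ and all special subspaces $E,E'$. Then $\mu_1*\dots*\mu_6$ is $\theta^{1/32}$-spread.
\end{lemma}

\begin{proof}
Put $\sigma_j=\mu_1*\dots*\mu_j$. We show by induction on $j\leq6$ that
\begin{equation}\label{ind}
\sigma_j(W)\ll_\Delta\theta^{2^{1-j}}\qquad\text{if }\dim W\leq j-1\text{ and }\deg W\leq\Delta.
\end{equation}
The hypothesis implies that each point has $\mu_1$-measure at most $\theta$. This gives the case $j=1$. It also shows that $\theta\geq|\SO_4(k)|^{-1}$, so we may assume that $q$ is large in terms of $\Delta$.

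Let $j\geq2$. We may take $W$ to be irreducible. The Cauchy--Schwarz inequality gives
\[
\sigma_j(W)^2=\Big(\sum_u\sigma_{j-1}(u)\sum_g\mu_j(g)1_{Wg^{-1}}(u)\Big)^2\leq\sum_{g,g'}\mu_j(g)\mu_j(g')\,\sigma_{j-1}(Wg^{-1}\cap Wg'^{-1}).
\]
Let $J=\{u:Wu=W\}$. This is a proper closed subgroup of degree $O_\Delta(1)$, so it has $O_\Delta(1)$ components. By Lemma \ref{subgroup}, $J^\circ$ preserves a special subspace $E$. Every coset $uJ^\circ$ is contained in $\{g:gE=uE\}$. Hence the terms with $g'\in gJ$ contribute $O_\Delta(\theta)$. In all other terms the intersection has dimension at most $j-2$ and bounded degree. These terms contribute $O_\Delta(\theta^{2^{2-j}})$ by the induction hypothesis. This proves \eqref{ind}. As $\dim\SO_4=6$, the case $j=6$ is the lemma.
\end{proof}

\subsection{Bounding the mass of a subvariety}

\begin{proof}[Proof of Proposition \ref{count}]
Let $\Omega$ be the set of $\bb$ such that the following hold for every $i=1,\dots,s$:
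\begin{enumerate}
\item[(i)] $(b_i)_{I_i}$ is invertible modulo $p_i$;
\item[(ii)] $(b_i)_{I_i}$ modulo $p_i$ lies outside $\mathcal E_{p_i}$;
\item[(iii)] $w_i(\bb)\geq p_i^{-1/200}$.
\end{enumerate}

Fix $i$ and write $p=p_i$ and $I=I_i$. Note that $p^{3/2}\leq N^{1/2}$ by \eqref{primes}. Since $X_i$ is uniform, we can bound the probability that (i) or (ii) fails by counting points $x\in S_N$.

If $d=4$, then (i) always holds because $p\nmid N$. If $d\geq5$ and (i) fails, the vector $z$ of coordinates outside $I$ satisfies $|z|^2\equiv N\bmod p$. There are $O(N^{d/2-2}/p)$ such $z$, and for each of them there are $O(N^{1+\varepsilon})$ choices of $x_I$.

If (i) holds and (ii) fails, then $x_I$ is a nonzero element of one of $O(p^{0.51})$ subgroups of index $p^3$. We fix $z$ and apply Lemma \ref{lattice}. The number of such $x$ is
\[
\ll p^{0.51}N^{d/2-2+\varepsilon}\big(N^{1/2}+Np^{-3/2}\big)\ll N^{d/2-1+\varepsilon}p^{-0.99}.
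\]

Given $b_i$, the class $b_{i-1}$ takes at most $M_{i-1}^d$ values, and $w_i(\bb)$ is the probability of the value taken. By \eqref{moduli}, condition (iii) therefore fails with probability at most $M_{i-1}^dp^{-1/200}\ll p^{-1/500}$. Summing over $i$ proves the first assertion.

Now let $\bb\in\Omega$. By \eqref{cond} and Lemma \ref{returns},
\[
\mu_{\bb,i}\{g:gE=E'\}\leq p_i^{1/200-1/100}\leq P^{-1/200}
\]
for all special subspaces $E,E'$. By Lemma \ref{conv}, the convolution of the six consecutive measures belonging to a subset $I$ is $P^{-1/6400}$-spread on the corresponding copy $\SO_4^I$ of $\SO_4$. The Lie algebras of these copies span $\mathfrak{so}_d$, so the multiplication map $\prod_I\SO_4^I\to G$ is dominant. The preimage of a proper closed subset of $G$ of degree at most $\Delta$ is thus a proper closed subset of degree $O_\Delta(1)$. Lemma \ref{SZ} with $m=1$ shows that it has measure $O_\Delta(P^{-1/6400})$.
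\end{proof}

\section{Estimates of \texorpdfstring{$\Sigma(\bg)$}{Sigma(g)}}\label{sec:complete}

It remains to prove Proposition \ref{strat}. We fix $m$ and $r=mn$. For $\nu\geq1$ we put $Q=q^\nu$, and we let $\Sigma_\nu(\bg)$ denote the sum \eqref{Sigma} formed over $k_\nu$. We first bound a high moment of $\Sigma_\nu$. We then compare this bound with the contribution of a single stratum as $\nu\to\infty$. In estimates that involve $Q$, the implied constants may depend on $q$, $\cF$ and $m$, but not on $\nu$. Only the exponents of $Q$ will matter.

\subsection{The dual sums}
For $\bv=(v_1,\dots,v_{2m})\in V(k_\nu)^{2m}$, define
\[
\Sigma_\nu^*(\bv)=\sum_{g\in G(k_\nu)}\prod_{j=1}^mK(gv_j)\overline{K(gv_{m+j})}.
\]
Expanding both sides and changing the order of summation shows that
\begin{equation}\label{duality}
\sum_{\bg\in G(k_\nu)^{2r}}|\Sigma_\nu(\bg)|^{2m}=\sum_{\bv\in V(k_\nu)^{2m}}|\Sigma^*_\nu(\bv)|^{2r}.
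\end{equation}
Recall that $\cF$ is ramified along the component $D$ of $Z_{\bar k}$. For $v\in V(\bar k)$, put $D_v=\{g:gv\in D\}$. This is an irreducible divisor in $G_{\bar k}$, because the orbit map is smooth and surjective with irreducible fibers.

\begin{lemma}\label{separate}
If $v,v'\in V(\bar k)$ and $v'\neq\pm v$, then there is some $g\in D_v$ with $gv'\notin Z$.
\end{lemma}

\begin{proof}
Let $t=v\cdot v'$, and for $u\in V(\bar k)$ put $C(u)=\{y\in V:u\cdot y=t\}$. This is a translate of a level set of the nondegenerate quadratic form on $u^\perp$. Since $\dim u^\perp\geq3$, it is irreducible of dimension $d-2$, and it spans the affine hyperplane $u\cdot y=t$. As $|u|^2=N\neq0$, the set $C(u)$ determines $u$ up to sign.

The projection of $v'$ to $v^\perp$ is nonzero. By Witt's theorem, the orbit of $v'$ under $\SO(v^\perp)$ is dense in $C(v)$. Hence $\{gv':gv=u\}$ is dense in $C(u)$ for every $u$. If the lemma were false, then $C(u)$ would be contained in $Z$, and would thus be a component of $Z_{\bar k}$, for every $u\in D$. This is impossible, because $D$ is infinite and $Z_{\bar k}$ has finitely many components.
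\end{proof}

\begin{lemma}\label{cancel}
Suppose that there is an index $j$ such that $v_i\neq\pm v_j$ for all $i\neq j$. Then $\Sigma^*_\nu(\bv)\ll Q^{e-1/2}$, uniformly in $\bv$.
\end{lemma}

\begin{proof}
The sum runs over the dense open set $U'=\{g:gv_i\in U\text{ for all }i\}$. Its summand is the trace function of a lisse sheaf $\cF_1\otimes\cF_2$ of weight zero. Here $\cF_1$ is the pullback of $\cF$ or $\cF^\vee$ by $g\mapsto gv_j$, and $\cF_2$ is the tensor product of the remaining pullbacks.

The orbit map is smooth and surjective with connected fibers, so $\pi_1(U'_{\bar k})\to\pi_1(U_{\bar k})$ is surjective. Hence $\cF_1$ is geometrically irreducible. It is ramified along $D_{v_j}$, since a smooth map has \'etale local sections through each of its $\bar k$-points. By Lemma \ref{separate}, $\cF_2$ is unramified along $D_{v_j}$.

If $\cF_1\otimes\cF_2$ had nonzero geometric coinvariants, there would be a nonzero map $\cF_2\to\cF_1^\vee$ over $U'_{\bar k}$. It would be surjective by irreducibility, and then $\cF_1$ would be unramified along $D_{v_j}$. This contradiction shows that $H_c^{2e}(U'_{\bar k},\cF_1\otimes\cF_2)=0$. By Deligne's theorem \cite[3.3.1]{Del}, the other cohomology groups have weights at most $2e-1$. They are the stalks at $\bv$ of constructible sheaves on $V^{2m}$, so their dimensions are bounded independently of $\bv$. The lemma follows from the trace formula.
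\end{proof}

If $\bv$ does not satisfy the hypothesis of Lemma \ref{cancel}, then its entries take at most $m$ values up to sign. There are $O(Q^{mn})$ such tuples, and for them we use the bound $\Sigma^*_\nu(\bv)\ll Q^e$. Since $r=mn$, the identity \eqref{duality} gives
\begin{equation}\label{moment}
\sum_{\bg\in G(k_\nu)^{2r}}|\Sigma_\nu(\bg)|^{2m}\ll Q^{2mn}Q^{2re-r}+Q^{mn}Q^{2re}\ll Q^{2re+mn}.
\end{equation}

\subsection{Bounds for \texorpdfstring{$\Sigma(\bg)$}{Sigma(g)}}
We now pass from \eqref{moment} to a stratification, by the argument of \cite{Xu,FKMS2}. We include the details.

\begin{lemma}\label{meansquare}
Let $X$ be a smooth geometrically connected variety over $k$ of dimension $z$. Let $\mathcal G_1,\dots,\mathcal G_l$, with $l\geq1$, be pairwise nonisomorphic irreducible lisse sheaves on $X$ that are pure of weight $w$. Let $t_\nu$ be the linear combination of their trace functions on $X(k_\nu)$ with nonzero integer coefficients $a_1,\dots,a_l$. Then
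\[
\limsup_{\nu\to\infty}\ Q^{-z-w}\sum_{x\in X(k_\nu)}|t_\nu(x)|^2\geq1.
\]
\end{lemma}

\begin{proof}
By the trace formula and Deligne's theorem, the expression inside the limit is
\[
\sum_{i,j}a_ia_j\operatorname{tr}\big(\mathrm{Frob}^\nu\mid(\mathcal G_i\otimes\mathcal G_j^\vee)_{\pi_1(X_{\bar k})}\big)+O(Q^{-1/2}).
\]
The sheaves $\mathcal G_i\otimes\mathcal G_j^\vee$ are semisimple and of weight zero. Hence Frobenius acts semisimply on these coinvariants, with eigenvalues of modulus one. By Schur's lemma, the eigenvalue $1$ occurs once if $i=j$, and does not occur otherwise. The Ces\`aro mean of the expression therefore tends to $\sum a_i^2\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strat}]
The summand in \eqref{Sigma} is the trace function of a sheaf on $G^{2r}\times V$. Let $\mathcal M$ be its direct image with compact support on $G^{2r}$. The trace function of $\mathcal M$ over $k_\nu$ is $\Sigma_\nu$. By (Q1), $\mathcal M$ has complexity $O_m(1)$. Its cohomology sheaves are mixed with integer weights, by \cite[3.3.1]{Del}.

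Put $W_0=G^{2r}$. Let $W_{i+1}$ be the complement in $W_i$ of the largest open subset on which $W_i$ is smooth and the cohomology sheaves of $\mathcal M|_{W_i}$ are lisse. We give each $W_i$ its reduced structure. These sets are defined over $k$, and their dimensions strictly decrease. By (Q1), (Q2) and induction, they have degree $O_m(1)$. We call the connected components of the sets $W_i\setminus W_{i+1}$ the strata. There are $O_m(1)$ strata, and their closures have degree $O_m(1)$. We need only consider the strata that have a $k$-point, and these are geometrically connected.

Let $X$ be such a stratum, of dimension $z$. In the Grothendieck group of lisse sheaves on $X$, write the alternating sum of the cohomology sheaves of $\mathcal M$ as $\sum a_i[\mathcal G_i]$, with the $\mathcal G_i$ irreducible and distinct and all $a_i\neq0$. Each $\mathcal G_i$ is pure of integer weight by \cite[3.4.1]{Del}, and $\sum|a_i|\operatorname{rank}\mathcal G_i\ll_m1$ by (Q1). If no weight exceeds $n$, then $\Sigma(\bg)\ll_mq^{n/2}$ on $X(k)$, uniformly in $q$.

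Otherwise, let $w\geq n+1$ be the largest weight that occurs. The constituents of smaller weight contribute $O(Q^{(w-1)/2})$ to $\Sigma_\nu$. Lemma \ref{meansquare} therefore gives $\sum_{X(k_\nu)}|\Sigma_\nu|^2\gg Q^{z+w}$ for infinitely many $\nu$. Since $|X(k_\nu)|\ll Q^z$, H\"older's inequality gives
\[
\sum_{\bg\in X(k_\nu)}|\Sigma_\nu(\bg)|^{2m}\gg Q^{z+mw}
\]
for these $\nu$. Comparing with \eqref{moment}, we obtain $z+mw\leq2re+mn$. Thus the codimension of $X$ in $G^{2r}$ is
\[
2re-z\geq m(w-n)\geq m.
\]
We take $B$ to be the union of the closures of these strata.
\end{proof}

\end{document}
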